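\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Con}{{\rm Con}^\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\title[Countable fundamental groups of asymptotic cones]{Finitely presented groups whose asymptotic cones have countable fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely presented group $\Gamma$ such that every countable abelian group is the fundamental group of some asymptotic cone of $\Gamma$. In particular, such a fundamental group can be non-trivial and countable, or even finite. This settles the finitely presented case of a question of Gromov. The main tool is a Higman embedding which keeps a given subgroup central and satisfies a quadratic relative isoperimetric inequality.
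\end{abstract}

\maketitle

\section{Introduction}

An asymptotic cone of a metric space records what is left of its geometry after the distances are divided by numbers tending to infinity. The idea comes from Gromov's work on polynomial growth \cite{Gro81}, and the construction in current use is due to van den Dries and Wilkie \cite{DW}. From a finitely generated group $G$, a non-principal ultrafilter $\omega$ and a scaling sequence $d$, it produces a complete homogeneous geodesic space $\Con(G,d)$.

Loops in this space come from long relations of $G$, and its fundamental group measures the obstruction to cutting such relations into boundedly many shorter ones. If every cone of $G$ is simply connected, then $G$ has a finite presentation with polynomially bounded Dehn function \cite{Gro93}. In the other direction, a quadratic isoperimetric inequality makes every cone simply connected \cite{Pap}.

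An essential loop in a cone typically has continuum many translates, so non-trivial fundamental groups tend to be very large. Gromov \cite{Gro93} asked whether the fundamental group of an asymptotic cone of a finitely generated group must be trivial or of cardinality continuum. The examples of Burillo \cite{Bur}, Erschler and Osin \cite{EO}, and Dru\c tu and Sapir \cite{DS} are all uncountable. Kent \cite{Kent} confirmed the dichotomy between trivial and uncountable for cones with cut points and for certain amalgams and HNN-extensions; see also \cite{CK}. In general the answer is negative. Olshanskii, Osin and Sapir \cite{OOS} found a central extension of a lacunary hyperbolic group with a cone whose fundamental group is $\Z$. Their group is not finitely presented, and the problem of finding a finitely presented example was singled out by Sapir \cite[Section 2.2]{Sap}.

Much less is known about cones of finitely presented groups. Cornulier and Tessera \cite{CT} obtained polycyclic groups whose cones have abelian, but uncountable, fundamental groups. Olshanskii and Sapir \cite{OS} constructed a finitely presented group having both simply connected and non-simply connected cones. Osin and Ould Houcine \cite{OO} carried some of the central extensions of \cite{OOS} into finitely presented groups by a center-preserving Higman embedding, and so obtained infinitely many non-homeomorphic cones. They distinguish these cones by counting the points needed to disconnect them, and their embedding gives no control over fundamental groups. Our main result provides such control.

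\begin{thm}\label{main}
There exists a finitely presented group $\Gamma$ with the following property. For every countable abelian group $\mathcal A$ there is a scaling sequence $d$ such that
$$\pi_1(\Con(\Gamma,d))\cong\mathcal A$$
for every non-principal ultrafilter $\omega$.
\end{thm}

Thus Gromov's dichotomy fails for finitely presented groups.

\begin{cor}
The fundamental group of an asymptotic cone of a finitely presented group can be infinite cyclic. It can also be finite and non-trivial.
\end{cor}

The theorem also sharpens the count in \cite{OO}, since the cones of $\Gamma$ fall into at least $2^{\aleph_0}$ homotopy types. Under the Continuum Hypothesis no finitely generated group has more \cite{KSTT}.

The proof has two ingredients. The first is the idea from \cite{OOS} of producing essential loops from large finite cyclic subgroups of the center, for which all translates of a loop are homotopic. The second is a new version of Higman's theorem \cite{Hig}. To keep a fundamental group countable, the embedding must create no essential loops of its own, and it must not fill the old ones. Here is a short form of the result; the full statement is Theorem \ref{emb}.

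\begin{thm}\label{short}
Let $G$ be a finitely generated group and $N$ a central subgroup such that $G$ and $G/N$ are recursively presented. Then $G$ embeds in a finitely presented group $\Gamma$ in which $N$ is central, and $\Gamma/N$ satisfies a quadratic isoperimetric inequality relative to three undistorted copies of $G/N$. Here a relation of length $l$ in one of these copies is given area $l^2$.
\end{thm}

Isoperimetric control over Higman embeddings is usually achieved with $S$-machines, as in \cite{BORS}. We proceed differently. We first encode the relations of $G$ in finitely many families $y_1^q\cdots y_{48}^q=1$, $q\in\Z$. We then impose each family by an amalgam with a CAT(0) Bestvina--Brady group.

Section 2 relates loops in cones to isoperimetric inequalities and proves a quadratic inequality for the amalgams just mentioned. The embedding theorem occupies Section 3. In Section 4 we construct the group to which it is applied and prove Theorem \ref{main}.

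\section{Loops in asymptotic cones and amalgamated products}

Every group below comes with a generating set. We write $\|W\|$ for the length of a word and $|g|$ for the word length of an element. A word is \emph{null} if it represents $1$. A \emph{decomposition} of a null word $W$ is an equality
$$W=\prod_i U_iW_iU_i^{-1}$$
in the free group, where the $W_i$ are null words, called \emph{cells}. Its \emph{cost} is $\sum\|W_i\|^2$. It is a \emph{$(K,r)$-division} if there are at most $K$ cells, $\|W_i\|\le r$, and $\|U_i\|\le Kr$.

Let $d=(d_t)$ be an increasing unbounded sequence of positive numbers. Points of $\Con(G,d)$ are represented by sequences $(g_t)$ in $G$ with $|g_t|=O(d_t)$. The distance between two sequences is $\lim^\omega|g_t^{-1}h_t|/d_t$, and sequences at distance zero are identified.

The first two lemmas are variants of arguments of Gromov \cite[5.F]{Gro93} and Papasoglu \cite{Pap}; compare \cite{OS,CK}. We prove them in the form needed here.

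\begin{lem}\label{divide}
For all $C,\e>0$ there are $K,\delta>0$ with the following property. Suppose that a null word $W$ of length at most $n$ has a decomposition of cost at most $Cn^2$ whose cells have length at most $\delta n$. Then $W$ has a $(K,\e n)$-division.
\end{lem}

\begin{proof}
We take $\delta\le\e/40$ small. If $\delta n<1$, then $W$ is freely trivial, so we may assume that $n$ is large. Take a van Kampen diagram given by the decomposition and attach a collar to make it a disc. Replace each cell of perimeter $l$ by a cylinder of circumference $l$ and height $l$, capped with a cone. After subdivision we get a simplicial disc $\Delta$ with $O(n^2)$ vertices and perimeter $O(n)$. Projecting the cylinders to their bases gives a map $\varphi$ from the vertices of $\Delta$ to the group. A path which enters a cylinder, reaches the cap and leaves again has length at least $2l$. Hence
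$$\dist(\varphi(x),\varphi(y))\le\dist_\Delta(x,y)+2\delta n.$$

Let $r=\lfloor\e n/40\rfloor$. Call a vertex \emph{hidden} if it is enclosed by a simple cycle of length at most $r$ lying at distance at least $r$ from it. If $x$ is more than $2r$ away from $\partial\Delta$, then each sphere about $x$ of radius between $r$ and $2r$ contains a simple cycle enclosing $x$. So either $x$ is hidden, or its $2r$-ball has at least $r^2$ vertices. It follows that there is a set $Z$ of vertices, of size bounded in terms of $C$ and $\e$, such that every non-hidden vertex is within $4r$ of $Z$. Send each non-hidden vertex to a nearest point of $Z$.

Let $Y$ be a component of the graph spanned by the hidden vertices. Among the simple cycles of length at most $r$ enclosing a fixed vertex of $Y$, choose one, $\gamma$, with maximal interior. No vertex of $\gamma$ is hidden, because a cycle hiding it would be disjoint from $\gamma$ and would enclose $\gamma$. Thus $Y$ lies inside $\gamma$, and every non-hidden neighbor of $Y$ is within $r$ of $\gamma$. Send all of $Y$ to the image of a vertex of $\gamma$.

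We obtain a simplicial map from $\Delta$ to the Rips complex of $(Z,\dist_\Delta)$ with parameter $10r$. The image of a boundary segment of length $r$ lies in one simplex. So the image of $\partial\Delta$ is homotopic to a loop with $O(1/\e)$ edges. There are only finitely many pairs consisting of a complex with boundedly many vertices and a null-homotopic loop of bounded length. Hence this loop can be contracted across boundedly many triangles. Applying $\varphi$, and adding one cell for each boundary segment, gives the required division.
\end{proof}

Fix a finitely generated group $G$, $\omega$ and $d$. Let $\mathcal L$ be the group of sequences $(W_t)$ of null words with $\|W_t\|=O(d_t)$, taken up to free equality $\omega$-almost surely. Let $\mathcal L_\e\le\mathcal L$ consist of the sequences for which there is $K$ such that $W_t$ has a $(K,\e d_t)$-division $\omega$-almost surely.

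\begin{lem}\label{pi}
Suppose that there are $K,\e_0>0$ such that, for every $\delta>0$ and all sufficiently large $t$, each null word of length $n\in[\delta d_t,\e_0d_t]$ has a $(K,n/2)$-division. Then $\pi_1(\Con(G,d))\cong\mathcal L/\mathcal L_\e$ for every positive $\e\le\e_0$.
\end{lem}

\begin{proof}
An element of $\mathcal L$ defines a Lipschitz loop at the base point. Freely equal words define paths with the same endpoints in the cone of the free group, which is an $\mathbb R$-tree. The corresponding loops are therefore homotopic within a set whose diameter is at most the sum of the rescaled lengths of the words. This gives a homomorphism $\mathcal L\to\pi_1(\Con(G,d))$.

Suppose that $\|W_t\|\le rd_t$ with $r\le\e_0$. If the loop is not constant, the hypothesis extends it to a map of a disc with at most $K$ holes. The image has diameter $O(r)$, and the holes are bounded by loops given by words of length at most $rd_t/2$. Choose the holes to be round and of at most half the diameter of the disc, and repeat the procedure in each hole. By completeness, the resulting map extends continuously to the whole disc, with image of diameter $O(r)$. In particular, $\mathcal L_{\e_0}$ lies in the kernel.

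Given any loop $\gamma$, inscribe in it the polygons with vertices $\gamma(j/2^m)$ whose sides are limits of geodesics. Consecutive polygons differ by triangles whose perimeters tend to $0$ uniformly as $m\to\infty$. Filling these triangles as above, we get a homotopy from $\gamma$ to one of the polygons. Hence the homomorphism is onto.

Finally, restrict a null-homotopy to a fine grid and represent the images of the grid points by sequences in $G$. This shows that the kernel lies in $\mathcal L_\e$ for every $\e>0$.
\end{proof}

We now introduce the pair of groups $A\le V$ used in our amalgams. Let $\Theta$ be the triangulated disc with vertices $o,u_j,v_j$ and triangles
$$(o,u_j,u_{j+1}),\qquad(v_j,u_j,u_{j+1}),\qquad(u_j,v_{j-1},v_j),\qquad j\in\Z/48.$$
It is a flag complex with boundary cycle $v_1\cdots v_{48}$, and
\begin{equation}\label{nbr}
\text{the neighbors in $\partial\Theta$ of any interior vertex lie on one edge of $\partial\Theta$.}
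\end{equation}
Let $R$ be the right-angled Artin group of $\Theta$, and let $R_0=\langle v_1,\dots,v_{48}\rangle$. The \emph{height} is the homomorphism $R\to\Z$ sending every vertex to $1$. Let $V$ be its kernel and $A=V\cap R_0$. These are Bestvina--Brady groups \cite{BB}, and presentations for them were found by Dicks and Leary \cite{DL}. The group $V$ has one generator $xy^{-1}$ for each edge $\{x,y\}$, and two relators $efg$, $gfe$ for each triangle with consecutive oriented edges $e,f,g$. For $e_j=v_jv_{j+1}^{-1}$ we have
\begin{equation}\label{A}
A=\langle e_1,\dots,e_{48}\mid e_1^q\cdots e_{48}^q=1,\ q\in\Z\rangle.
\end{equation}

\begin{lem}\label{cat}
$V$ is a CAT(0) group.
\end{lem}

\begin{proof}
Make the three kinds of triangles isosceles, with angles $30^\circ$, $40^\circ$ and $70^\circ$, respectively, at the vertex listed first. All angles are acute, and the angle sum at each interior vertex is at least $2\pi$. Give the same shapes to the $2$-cells of the presentation complex of $V$, so that each triangle of $\Theta$ contributes a flat torus.

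Let $\mathcal M$ be the medial graph of $\Theta$. Its vertices are the midpoints of the edges, and it has an edge across each corner of each triangle, of length equal to the angle. The link of the vertex of the presentation complex is a double cover of $\mathcal M$ in which each medial triangle is covered by a hexagon. We must show that this link has girth at least $2\pi$ \cite[II.5.6]{BH}.

Medial triangles have length $\pi$. Any other simple cycle $\gamma$ in $\mathcal M$ encloses a non-empty set $U$ of interior vertices of $\Theta$. If $U$ contains all the $u_j$, then it contains $o$. So the subcomplex spanned by $U$ has Euler characteristic $\chi\ge1$. Let $t_i$ be the number of triangles with exactly $i$ vertices in $U$. In a triangle with $i=1$ or $2$, one vertex is separated by $\gamma$ from the other two; let $\theta_i$ be the sum of the angles at these vertices. In such a triangle $\gamma$ crosses either this corner or both of the others, so $\gamma$ has length at least $\theta_1$. Summing the angles at $U$ gives
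$$2\pi|U|\le\theta_1+(\pi t_2-\theta_2)+\pi t_3.$$
The set $U$ spans $(t_2+3t_3)/2$ edges. Therefore $\theta_1\ge2\pi|U|-\pi(t_2+t_3)=2\pi\chi\ge2\pi$.

A simple cycle in the link projects to a closed path in $\mathcal M$ without backtracking. If this path is simple, it is not a medial triangle, as those do not lift. Otherwise it splits into two closed paths, each containing a simple cycle. In both cases its length is at least $2\pi$.
\end{proof}

The next lemma says that $A$ is undistorted in $V$, and malnormal up to cyclic subgroups with a linear estimate.

\begin{lem}\label{maln}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item[(a)] $|a|_A\le C|a|_V$ for all $a\in A$.
\item[(b)] If $ag'=ga'$ with $a,a'\in A$ and $g,g'\in V\setminus A$, then $a=be_j^qb'$ for some $j,q$ and some $b,b'\in A$ with $|b|_A,|b'|_A\le C(|g|_V+|g'|_V)$.
\end{enumerate}
\end{lem}

\begin{proof}
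We work in the standard CAT(0) cube complex of $R$, whose hyperplanes are labeled by vertices of $\Theta$. Crossing hyperplanes have adjacent labels. See \cite[Section 2]{Gen} for the basic facts on projections. Let $Y$ be the convex subcomplex with vertex set $R_0$, and let $p$ be the projection to $Y$. A hyperplane which is adjacent to $Y$ but does not cross it has an interior label. We shall use the identity
\begin{equation}\label{block}
v_1^{h}\,v_j^\alpha v_{j+1}^\beta\,v_1^{-h'}=(v_1^hv_j^{-h})\,e_j^{h+\alpha}\,(v_{j+1}^{h'}v_1^{-h'}),\qquad h'=h+\alpha+\beta.
\end{equation}
Since $v_1^hv_j^{-h}=e_1^h\cdots e_{j-1}^h$, the two bracketed elements have $A$-length $O(|h|)$ and $O(|h'|)$.

We claim that if $g\in V$ and $|g|_V=r$, then
\begin{equation}\label{proj}
p(g)=bv_1^h\quad\text{with}\quad b\in A,\quad|b|_A=O(r),\quad|h|\le2r.
\end{equation}
Join $1$ to $g$ by an edge path $g_0,\dots,g_{2r}$ with heights $0$ and $1$. Its projection moves exactly when the path crosses a hyperplane that meets $Y$. Split the word read along the projection, from left to right, into maximal blocks whose letters lie on one edge of $\partial\Theta$.

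Suppose that a block other than the first begins at time $t$. At some time $s$ during the preceding block, a letter was read which does not lie on a common edge with the letter read at time $t$. No hyperplane separates both $g_s$ and $g_t$ from $Y$. Indeed, one closest to $Y$ would have an interior label and would cross the hyperplanes traversed at times $s$ and $t$, contrary to (\ref{nbr}). Hence $\dist(g_t,Y)\le t-s$, and the height of the projection at the beginning of the block is at most $t-s+1$ in absolute value. These bounds add up to $O(r)$. Applying (\ref{block}) to every block proves (\ref{proj}). Taking $g\in A$ gives (a).

In (b), the subcomplexes $Y$ and $gY$ are disjoint, so they are separated by a hyperplane with an interior label. Both $g$ and $ag'$ lie in $gY$. Every hyperplane separating $p(g)$ from $p(ag')=ap(g')$ meets both $Y$ and $gY$. By (\ref{nbr}), $p(g)^{-1}ap(g')=v_j^\alpha v_{j+1}^\beta$ for some $j,\alpha,\beta$. Now apply (\ref{proj}) to $g$ and $g'$, and use (\ref{block}).
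\end{proof}

Let $H$ be a finitely generated group and $N$ a central subgroup. Let $\mathbf H$ be the central product of three copies $H_1,H_2,H_3$ of $H$, that is, their direct product with the three copies of $N$ identified. Suppose that for each $i$ in a finite set $I$ we are given an index $c(i)\in\{1,2,3\}$ and a homomorphism $\psi_i\colon A\to\mathbf H$. Assume that each $\psi_i(e_j)$ is represented by a word $y_{ij}$ not involving the generators of $H_{c(i)}$. Take copies $V_i,V_i'$ of $V$ for $i\in I$, and write $e_{ij},e'_{ij}$ for the copies of $e_j$ in them.

Define $\Gamma(H,N,\psi)$ to be the amalgam of the \emph{core}
$$P=\prod_{i\in I}V_i\times\mathbf H$$
with the \emph{leaves} $V_i'\times H_{c(i)}$, $i\in I$, along the edge groups $E_i\cong A\times H_{c(i)}$. The subgroup $H_{c(i)}$ and its generators are shared by the core and the leaf, and $A$ is attached by the \emph{gluing relations}
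\begin{equation}\label{glue}
e'_{ij}=e_{ij}y_{ij},\qquad j=1,\dots,48.
\end{equation}
The map $E_i\to P$ is injective because $A$ embeds in $V_i$. The subgroup $N$ is central in $\Gamma(H,N,\psi)$, and the quotient by it is $\Gamma(H/N,1,\psi)$. The use of the graph of $\psi_i$ in (\ref{glue}) is borrowed from Higman's rope trick \cite[IV.7]{LS}.

Call a finite subset $\Xi$ of a finitely generated group \emph{straight} if there is $C$ such that, for $x,y\in\Xi$, the equality $gx^p=y^qg'$ implies
$$\dist(gx^{\lfloor tp\rfloor},y^{\lfloor tq\rfloor})\le C(|g|+|g'|+1)\quad\text{for all }t\in[0,1].$$
Every finite subset of a CAT(0) group is straight, by the existence of axes and the convexity of the metric. A product of straight sets is straight in the direct product. We can now state the main result of this section.

\begin{lem}\label{comb}
Let $\Gamma=\Gamma(H,1,\psi)$, and suppose that the coordinates of the elements $\psi_i(e_j)$ form a straight subset of $H$. Then $P$ is undistorted in $\Gamma$. Moreover, every null word of length $n$ has a decomposition of cost $O(n^2)$ whose cells are gluing relators and null words of the core and of the leaves.
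\end{lem}

\begin{proof}
\emph{Step 1: distortion.} Given a finitely generated group $B$ and homomorphisms $\psi_i\colon A\to B$, let $\Gamma_B$ denote the simpler amalgam with core $\prod V_i\times B$, leaves $V_i'$ and edge groups $A$, attached as in (\ref{glue}). It retracts onto $V_i$: identify $V_i'$ with $V_i$ and kill all other generators. A word representing an element of the core is a product of generators of the core and of subwords representing elements of edge groups. By the retractions and Lemma \ref{maln}(a), each such element has $A$-length at most proportional to the length of the subword. So the core of $\Gamma_B$ is undistorted.

For $c=1,2,3$, form $\Gamma_{H_c}$ using the $c$-th coordinates of the $\psi_i$. There is a homomorphism $\Gamma\to\Gamma_{H_c}$ which kills the other two copies of $H$, sends $V_i'$ to $V_i$ when $c(i)=c$, and fixes the remaining generators. These three homomorphisms show that $P$ is undistorted in $\Gamma$. By Lemma \ref{maln}(a), the edge groups of $\Gamma$ and $\Gamma_B$ are undistorted too.

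\emph{Step 2: reduction to ladders.} Call a word \emph{reduced} if it is written as $p_0l_1p_1\cdots l_sp_s$, with core syllables $p_j$ and leaf syllables $l_j$, and traces a geodesic in the Bass--Serre tree. A \emph{ladder} is a pair of reduced words representing the same element, viewed as a null word. We show that it suffices to decompose ladders at quadratic cost.

Let $F(n)$ be the largest cost needed to convert a word $W$ of length at most $n$, representing an element of $P$, into a shortest word in the generators of $P$. Split $W$ into halves $W'W''$. Write $W'=W_0x_1W_1x_2\cdots$, where each $W_j$ is the longest prefix of the remaining word that represents an element of $P$, and each $x_j$ is a letter of some $V_i'$. Convert each $W_j$ into a shortest word in the generators of $P$. If $x_j$ and $x_{j+1}$ belong to the same $V_i'$ and $W_j\in E_i$, rewrite $W_j$ further in the generators of that leaf, at cost $O(\|W_j\|^2)$. The result is a reduced word, and by Step 1 its length is $O(n)$. Do the same with $(W'')^{-1}$. What remains is a ladder of length $O(n)$. Thus the cost for $W$ is at most
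$$\sum F(n_j)+O(n^2),\qquad\text{where}\quad n_j\le\lceil n/2\rceil,\quad\sum n_j\le n.$$
Since $\sum n_j^2\le\frac23n^2$ for $n\ge2$, induction gives $F(n)=O(n^2)$.

The two sides of a ladder of length $n$ cross the same edges of the tree. At each crossing they differ by an element of an edge group, which we call a \emph{rung}. By Step 1, rungs have length $O(n)$ in the edge groups. They cut the ladder into two end pieces and a row of quadrilaterals, which lie alternately in leaves and in the core. The \emph{width} of a quadrilateral is $1$ plus the total length of its two syllables. The widths add up to $O(n)$.

\emph{Step 3: ladders in $\Gamma_B$.} Assume that the elements $\psi_i(e_j)$ lie in a straight subset of $B$. Each rung borders exactly one leaf quadrilateral, say of width $m$, and the syllables of that quadrilateral are not in $A$. By Lemma \ref{maln}(b), the rung can be written as $be_j^qb'$ with $|b|_A,|b'|_A=O(m)$. As $\langle e_j\rangle$ is undistorted, $|q|=O(n)$. Transferring all these words between the leaves and the core takes $O(n^2)$ gluing relators. The two end pieces cost $O(n^2)$.

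Now count the words $b,b'$ as part of the widths of the adjacent quadrilaterals. The widths still add up to $O(n)$. The other two sides of each quadrilateral are now powers, with exponents $O(n)$, of elements of a fixed straight subset of a leaf or of the core. A quadrilateral of width $m$ can therefore be cut into $\lceil n/m\rceil$ null words of length $O(m)$. This costs $O(nm+m^2)$, and the total is $O(n^2)$.

\emph{Step 4: ladders in $\Gamma$.} Consider a core quadrilateral of width $m$ with rungs $(a,h)\in E_i$ and $(a',h')\in E_{i'}$, where $c(i)\ne c(i')$. Projecting to $V_i$ and $V_{i'}$, we get $|a|_A,|a'|_A=O(m)$. Projecting next to $H_{c(i)}$ and $H_{c(i')}$, we get $|h|,|h'|=O(m)$. So all such quadrilaterals can be removed at total cost $O(n^2)$. This leaves ladders of total length $O(n)$, in each of which $c(i)$ has a constant value $c$.

The core and the leaves with $c(i)=c$ generate $\Gamma_B\times H_c$, where $B$ is the product of the other two copies of $H$ and of the groups $V_i$ with $c(i)\ne c$. At quadratic cost, we move the letters of $H_c$ to the end of the word and delete the null word which they form. What is left is a ladder in $\Gamma_B$, and Step 3 applies.
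\end{proof}

\section{Center-preserving Higman embeddings with quadratic relative area}

Higman's embedding can be made undistorted \cite{Ol}, and it can be made to preserve the center \cite{Ould,OO}. We also need to control area. Part (c) of the next theorem will prevent new essential loops. Part (d) will protect the old ones: it says that a long relator of $G$ takes effect in $\Gamma$ only in diagrams of exponential size. Parts (a)--(c) are the precise form of Theorem \ref{short}.

\begin{thm}\label{emb}
Let $G=\langle X\mid\mathcal R\rangle$, where $X$ is finite and $\mathcal R$ is recursively enumerable. Let $N$ be a central subgroup such that $G/N$ is recursively presented. Then there are a constant $C$ and a finite presentation of a group $\Gamma$, whose generators include three copies of $X$, such that the following hold.
\begin{enumerate}
\item[(a)] Each copy of $X$ defines an embedding $G\to\Gamma$. The three embeddings agree on $N$, and $N$ is central in $\Gamma$.
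\item[(b)] The three copies of $G/N$ are undistorted in $\Gamma/N$.
\item[(c)] Every null word $W$ of $\Gamma/N$ has a decomposition of cost at most $C\|W\|^2$ whose cells are defining relators of $\Gamma$, their inverses, and \emph{$X$-cells}, that is, copies of words in $X$ which are null in $G/N$.
\item[(d)] Let $\widetilde G$ be a group generated by $X$ which maps onto $G$, and suppose that $\widetilde N=\ker(\widetilde G\to G/N)$ is central. Suppose also that all words of $\mathcal R$ of length at most $\tau$ are null in $\widetilde G$. If a decomposition of the empty word consists of $X$-cells and at most $2^\tau/C$ defining relators and their inverses, then the product of the values of its $X$-cells in $\widetilde N$ is trivial.
\end{enumerate}
\end{thm}

The proof needs two lemmas. The first allows us to store an arbitrary sequence of group elements at integer addresses. Let $s\ge24$ be even, and put
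$$a(n)=a_1^na_2^n\cdots a_s^n.$$
Let $Q$ be a group with a generating set $Y$, possibly infinite, and let $N$ be a central subgroup. Let $f$ assign a word in $Y$ to each element of a set $S\subseteq\Z\setminus\{0\}$. Define
$$H(Q,N,f)=\langle Q,a_1,\dots,a_s\mid[a_j,N]=1\ (j\le s),\ a(n)=f(n)\ (n\in S)\rangle.$$
Its quotient by $N$ is $H(Q/N,1,f)$.

\begin{lem}\label{store}
The group $Q$ embeds in $H=H(Q,N,f)$. If $N=1$, then the following also hold.
\begin{enumerate}
\item[(a)] Every null word $W$ of $H$ has a decomposition into cells $(a(n_i)f(n_i)^{-1})^{\pm1}$ with $\sum|n_i|\le\|W\|$, and null words of $Q$. The latter are made of letters of $W$ and of the words $f(n_i)^{\pm1}$, each occurrence being used at most once.
\item[(b)] If $Y$ is finite and $\|f(n)\|\le|n|$ for all $n$, then $Q$ is undistorted in $H$.
\item[(c)] If $Y$ is finite, then every finite set of conjugates of powers of $a_1,\dots,a_s$ is straight.
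\end{enumerate}
\end{lem}

\begin{proof}
Split $a(n)$ into halves $a'(n)a''(n)$, which lie in the free groups $F',F''$ on the two halves of the alphabet. The elements $a'(n)$, $n\in S$, freely generate a subgroup of $F'$, and likewise for $a''(n)$. So $H$ is the amalgam of $Q*_N(N\times F')$ and $N\times F''$ along the product of $N$ with a free group, in which $a'(n)^{-1}f(n)$ is identified with $a''(n)$. Hence $Q$ embeds.

Let $N=1$. Take a diagram for $W$ over the relators $a(n)f(n)^{-1}$ and the null words of $Q$, with the least possible number of cells of the first kind. Since $Q$ embeds, no simple cycle of $Y$-edges encloses a cell of the first kind. So the components of the subcomplex formed by the $Y$-edges and $Q$-cells are simply connected. Collapse each of them to a point. We get a planar diagram $\Delta$ whose faces are labeled by words $a(n_i)^{\pm1}$.

No face has an edge in common with itself, since all letters of $a(n)$ have the same sign. Suppose that a common arc of two faces meets three syllables of one of them. The label of the arc then determines $n_i$, the orientation and the position of the arc. So the two original cells cancel, contrary to minimality. Thus a common arc takes up at most $1/12$ of the perimeter of either face. By Greendlinger's lemma \cite[V.4]{LS}, the faces can be removed one at a time so that each has at most three arcs in common with the remaining ones. Hence, if $\ell=s\sum|n_i|$ is the total perimeter of the faces, the common arcs have total length at most $\ell/4$. Therefore
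\begin{equation}\label{half}
\text{at least $\ell/2$ edges of faces lie on $\partial\Delta$.}
\end{equation}
In particular $\ell\le2\|W\|$. Treating each collapsed component as a single cell gives (a).

For (b), apply this to $W=UZ^{-1}$, where $U$ is any word and $Z$ is a word in $Y$ representing the same element. The boundary of the component containing the side $Z$ consists of $Z$ and a path of length at most $\|U\|+\sum\|f(n_i)\|$. By (\ref{half}), $\ell\le2\|U\|$, so this length is at most $2\|U\|$.

For (c), it suffices to consider an equality $ga_i^p=a_j^qg'$. Put $m=|g|+|g'|+1$ and take the corresponding diagram. At most $\ell/12$ edges of faces are labeled by $a_i$ or $a_j$, so (\ref{half}) gives $\ell\le3m$. If $|p|>4m$, some edge of the side $a_i^p$ lies neither on a face nor on the sides $g,g'$. The boundary traverses this edge twice, in opposite directions, so the edge also lies on the side $a_j^q$. The case $q=0$ shows that $\langle a_i\rangle$ is infinite and undistorted. In general, either $|p|,|q|\le4m$, or $i=j$ and $g,g'$ are powers of $a_i$ with exponents $O(m)$. In both cases the required inequality follows.
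\end{proof}

The second lemma produces any recursively enumerable set of words from a recursion which at least halves its argument. It is a contracting version of Conway's arithmetic coding of register machines \cite{Con}.

\begin{lem}\label{machine}
Let $\mathcal R_0,\mathcal R_1$ be recursively enumerable sets of words in $X$, both containing the empty word. There are an integer $D\ge1$ and a function $f$ from $\Z$ to words in $X$ such that the following hold.
\begin{enumerate}
\item[(a)] For each residue $\rho$ modulo $D$, either $f(n)$ is empty for all $n\equiv\rho$, or
$$f(n)=x_\rho f(\lambda_\rho n)\quad\text{for all }n\equiv\rho.$$
Here $\|x_\rho\|\le1$, $0<\lambda_\rho\le1/2$, and $\lambda_\rho n\in\Z$ for all $n\equiv\rho$.
\item[(b)] The word $f(0)$ is empty, and $\|f(n)\|\le\log_2|n|$ for $n\ne0$.
\item[(c)] There are unions $J_0,J_1$ of residue classes modulo $D$ such that $f(J_0)=\mathcal R_0$ and $f(J_1)=\mathcal R_1$.
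\end{enumerate}
\end{lem}

\begin{proof}
We use deterministic register machines \cite{Min}, with an extra instruction that prints a letter. Assign distinct odd primes to the states and registers. An integer $n$ codes a configuration if it is divisible by exactly one state prime, and by that prime only once. The exponents of the register primes in $n$ are the contents of the registers. A step multiplies $n$ by a positive rational number $\mu$, which is determined by the set of assigned primes dividing $n$.

First fix a machine which prints the word coded by the content of one register and then stops, and which does not use the prime $3$. Choose $c$ such that $\mu\le3^c/2$ for all its multipliers. Replace each $\mu$ by $\mu/3^c$, and stop if $3^c\nmid n$.

Next, for $j=0,1$, take a machine which does the following when started with $e$ in its input register and zero in the other registers. Without printing, it computes the code of the $e$-th word of $\mathcal R_j$ and the number $T$ of steps which the printer needs for that word. It puts $cT$ in the register of the prime $3$, clears its working registers, and passes control to the printer. Choose $c'$ such that $\mu\le2^{c'}/2$ for all multipliers of these two machines. Replace each of them by $\mu/2^{c'}$, and stop if $2^{c'}\nmid n$. We also stop at every integer which codes no configuration, in particular at $0$.

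Let $f(n)$ be the word printed starting from $n$. The action taken at $n$ depends only on $n$ modulo a suitable $D$, and every step at least halves $|n|$. This gives (a) and (b). Let $J_j$ be the set of codes of initial configurations of the machine for $\mathcal R_j$. A run from $n\in J_j$ either exhausts the factors $2$ before printing begins, or prints a whole word of $\mathcal R_j$. For each input, the second case occurs when $n$ has enough factors $2$. This gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{emb}]
Let $\mathcal R_0$ be $\mathcal R$ together with the empty word, and let $\mathcal R_1$ be the set of null words of $G/N$. Take $f$ from Lemma \ref{machine}, and let $H=H(G,N,f)$ with $s=24$ and $S=\Z\setminus\{0\}$. We mark words in the three copies of the generators of $H$ by superscripts.

Consider the following relations, in which $n=Dq+\rho$, $0\le\rho<D$ and $c=1,2,3$:
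\begin{align}
&a(n)^{(c)}=1\quad\text{or}\quad a(n)^{(c)}=x_\rho^{(c)}a(\lambda_\rho n)^{(c)},&&\text{as in Lemma \ref{machine}(a)},\label{r1}\\
&a(n)^{(c)}=1&&\text{if }\rho\in J_0,\label{r2}\\
&a(n)^{(c)}=a(n)^{(1)}&&\text{if }\rho\in J_1.\label{r3}
\end{align}
Together with the commutators of generators from different copies, they present the central product $\mathbf H$. Indeed, they hold in $\mathbf H$. Conversely, (\ref{r1}) implies $a(n)=f(n)$ in each copy, by induction on $|n|$. Then (\ref{r2}) gives the relations of $G$. Finally, (\ref{r3}) identifies the three copies of $N$, which makes them central.

These relations form finitely many families $W_i(q)=1$, where $i\in I$ and $q\in\Z$. Each family avoids the generators of some copy $H_{c(i)}$. The word $W_i(q)$ is freely equal to a product of fixed words and at most $48$ factors $a_j^{kq}$ with fixed integers $k$. Moving the fixed words to the right, we get an equality
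$$W_i(q)=y_{i1}^q\cdots y_{i,48}^q\,W_i(0)$$
in the free group, where each $y_{ij}$ is a conjugate of a power, possibly trivial, of one of the letters $a_l^{(c)}$. By (\ref{A}), the map $e_j\mapsto y_{ij}$ defines a homomorphism $\psi_i\colon A\to\mathbf H$. We set $\Gamma=\Gamma(H,N,\psi)$. Part (a) follows from Lemma \ref{store}.

As defining relators of $\Gamma$ we take the following finite set:
\begin{itemize}
\item the relators of the groups $V_i$ and $V_i'$;
\item the commutators of generators of different members of the list $V_i$ $(i\in I)$, $H_1$, $H_2$, $H_3$;
\item the commutators of generators of $V_i'$ with generators of $H_{c(i)}$;
\item the gluing relators (\ref{glue}) and the words $W_i(0)$.
\end{itemize}
By Lemma \ref{cat}, $V$ satisfies a quadratic isoperimetric inequality. Substitute (\ref{glue}) into the null word $(e'_{i1})^q\cdots(e'_{i,48})^q$, collect the letters $e_{ij}$, and delete the null word which they form. This derives $W_i(q)$ from $O(q^2+1)$ of the listed relators. So these relators do present $\Gamma$. Furthermore, $a(n)f(n)^{-1}$ is a product of conjugates of relators (\ref{r1}) whose arguments decrease geometrically from $n$. Hence it follows from $O(n^2)$ defining relators.

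We have $\Gamma/N=\Gamma(H/N,1,\psi)$ and $H/N=H(G/N,1,f)$. Lemma \ref{comb} applies by Lemma \ref{store}(c). Together with Lemma \ref{store}(b), it gives (b). It also reduces (c) to null words of the core and of the leaves. These groups are direct products of copies of $V$ and $H/N$, so it remains to treat null words of $H/N$. For them, (c) follows from Lemma \ref{store}(a) and the preceding paragraph.

To prove (d), construct $\widetilde H=H(\widetilde G,\widetilde N,f)$ and its central product $\widetilde{\mathbf H}$. All relations (\ref{r1}) and (\ref{r3}) hold in $\widetilde{\mathbf H}$. By Lemma \ref{machine}(b), so do the relations (\ref{r2}) with $|n|\le2^\tau$. Let $m$ be the number of defining relators and their inverses in the given decomposition. If $m=0$, it suffices to evaluate the decomposition in $\widetilde{\mathbf H}$. Otherwise, for $C\ge2D$, all words $W_i(q)$ with $|q|\le m$ are null in $\widetilde{\mathbf H}$. Apply Lemma \ref{store}(a) to the presentation (\ref{A}), that is, with $Q=1$ and $s=48$. We conclude that
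\begin{equation}\label{local}
U(y_{i1},\dots,y_{i,48})=1\text{ in }\widetilde{\mathbf H}\quad\text{whenever $U$ is null in $A$ and }\|U\|\le m.
\end{equation}

Let $\mathcal X$ be the disjoint union of the Cayley graphs of all cosets of the core and of the leaves in $\Gamma/N$. Let $\mathcal Y$ be the analogous union for the edge groups. The groups $\prod V_i\times\widetilde{\mathbf H}$ and $V_i'\times\widetilde H$ are central extensions of the core and of the leaves by $\widetilde N$. Evaluating labels of closed paths in them defines a homomorphism
$$\kappa\colon Z_1(\mathcal X)\to\widetilde N$$
on integral $1$-cycles. Let $\iota,\iota'\colon C_1(\mathcal Y)\to C_1(\mathcal X)$ be the chain maps induced by the inclusions of the edge groups in the core and in the leaves, respectively.

The cells of our decomposition define cycles in the Cayley graph of $\Gamma/N$ whose sum is zero. The cells other than gluing relators lift to $\mathcal X$. Let $z$ be the sum of these lifts; then $\kappa(z)$ is the product of the values of the $X$-cells. Each gluing relator is the image of $\pm(\iota'-\iota)e$ for an edge $e$ of $\mathcal Y$ labeled by a generator of $A$. The kernel of the map from $C_1(\mathcal X)$ to the chains of the Cayley graph is spanned by the chains $(\iota'-\iota)e$, where $e$ is an edge of $\mathcal Y$ labeled by a generator of $H$. Therefore
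$$z=\iota b-\iota'b$$
for a chain $b\in C_1(\mathcal Y)$ containing at most $m$ edges labeled by generators of $A$, counted with multiplicity.

The part of $z$ lying in the leaves is a cycle, and $\iota'$ is induced by an embedding of graphs. So $b$ is a cycle. Write it, without cancellation, as a sum of closed paths. For each of these paths, the $A$-letters of its label form a null word $U$ of $A$ of length at most $m$. The values of $\kappa$ on the two images of the path differ by $U(y_{i1},\dots,y_{i,48})$. By (\ref{local}), $\kappa(z)$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first construct the group $G$. Fix a recursive list of pairs $(r_k,\mathcal P_k)$, $k\ge1$, where $r_k\ge1$ and $\mathcal P_k$ is a finite subset of $\Z^{r_k}$, in which every such pair occurs infinitely often. Put $h_k=kr_k$, and define
$$\phi_k\colon\Z^{r_k}\to\Z^{r_k},\qquad\phi_k(s_1,s_2,\dots,s_{r_k})=h_k^2\,(s_1,2s_2,\dots,r_ks_{r_k}).$$
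Let
$$N_k=\Z^{r_k}/\phi_k(\Z^{r_k}),\qquad N=\bigoplus_kN_k,\qquad N_{<k}=\bigoplus_{j<k}N_j.$$
Let $\widetilde N^{(k)}$ be obtained from $N$ by replacing the summand $N_k$ with $\Z^{r_k}/\phi_k(\langle\mathcal P_k\rangle)$. We write $|\nu|_1$ for the $\ell^1$-norm on $\Z^{r_k}$. In the cone, the cyclic factors of $N_k$ will become circles of increasing size, and the vectors of $\mathcal P_k$ will become relations between these circles.

The \emph{complexes of level $k$} are the following finitely many disjoint oriented surfaces. They are tiled by unit squares, and each square is \emph{colored} by $0$ or by a standard basis vector of $\Z^{r_k}$ or its negative.
\begin{itemize}
\item For every $b\le h_k^2$ and every coloring of the $b\times b$ grid, there is one disc with that coloring.
\item For every $\rho\in\mathcal P_k$ there is a \emph{pillow}. This is a sphere made of two $b\times b$ grids glued along their boundaries, where $b=\lceil\sqrt{|\phi_k(\rho)|_1}\,\rceil+1$. The colors on its front add up to $\phi_k(\rho)$, and all colors on its back are $0$.
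\end{itemize}
Choose integers $L_k$ recursively, and put $d_k=h_kL_k$. We require $L_k$ to exceed the number of edges of level $k$ and, for $k>1$, to satisfy
\begin{equation}\label{L}
L_k>kd_{k-1},\qquad L_k>192\sum_{j<k}r_j^2h_j^2L_j.
\end{equation}
Orient the edges $e$ of level $k$, and give them distinct addresses $n_e\in(L_k,2L_k]$.

Let $Q$ be generated by $N$ and by the edges of all levels, subject to the relations saying that $N$ is central and that the boundary of each square equals its color. We define
$$G=H(Q,N,f),\qquad\text{where }s=24\text{ and }f(n_e)=e.$$
Here we rename the letters $a_j$ as $x_j$, and put $X=\{x_1,\dots,x_{24}\}$. Replacing each edge $e$ by $x_1^{n_e}\cdots x_{24}^{n_e}$ turns edge paths into words in $X$. The words obtained from boundaries of unit squares, and their inverses, are called \emph{square words}. At level $k$ their lengths lie between $96L_k$ and $192L_k$.

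The set $X$ generates $G$, and the square words present $G/N$. A recursive set $\mathcal R$ of relators of $G$ consists of words of three kinds. Those of the first kind say that square words are central. Those of the second kind say that square words of equal colors are equal, of opposite colors are inverse, and of color $0$ are trivial. Those of the third kind are the powers, with exponent $ih_k^2$, of square words colored by the $i$-th basis vector of $\Z^{r_k}$.

Define $\widetilde G^{(k)}$ in the same way as $G$, with $\widetilde N^{(k)}$ in place of $N$.

\begin{lem}\label{G}
The following hold.
\begin{enumerate}
\item[(a)] $N$ and $\widetilde N^{(k)}$ embed as central subgroups in $G$ and $\widetilde G^{(k)}$, respectively.
\item[(b)] All words of $\mathcal R$ of length less than $d_k$ are null in $\widetilde G^{(k)}$.
\item[(c)] Every null word $W$ of $G/N$ has a decomposition into square words of cost $O(\|W\|^2)$.
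\end{enumerate}
\end{lem}

\begin{proof}
The total color of each pillow vanishes both in $N$ and in $\widetilde N^{(k)}$. So the coloring is a coboundary with either group of coefficients. A $1$-cochain with this coboundary defines a retraction $Q\to N$, and likewise for $\widetilde N^{(k)}$. Now (a) follows from Lemma \ref{store}.

The only relators which can fail in $\widetilde G^{(k)}$ are those of the third kind and of level $k$. They have length at least $h_k^2L_k\ge d_k$. This proves (b).

For (c), apply Lemma \ref{store}(a) to $H(Q/N,1,f)$. When edges are replaced by words in $X$, the cells of the first kind become freely trivial. The other cells are null words of $Q/N$, and the addresses of all their letters add up to at most $\|W\|$.

Sending an edge from $u$ to $v$ to $u^{-1}v$ defines a homomorphism from $Q/N$ to the free group on the vertices. It shows that every non-empty null word of $Q/N$ has a non-empty subword which is a closed edge path. Removing such subwords one after another, we decompose $W$ into closed edge paths of lengths $l_i$ and levels $k_i$, with $\sum l_iL_{k_i}\le\|W\|$. In a square grid or a pillow of any size, a closed path of length $l$ bounds $O(l^2)$ squares, with an absolute constant. The total cost is $O(\sum l_i^2L_{k_i}^2)=O(\|W\|^2)$.
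\end{proof}

From now on, $\Gamma$ is the finitely presented group which Theorem \ref{emb} provides for $G=\langle X\mid\mathcal R\rangle$ and $N$. By Theorem \ref{emb}(c) and Lemma \ref{G}(c), there is $C_1\ge1$ such that every null word $W$ of $\Gamma/N$ has a \emph{standard} decomposition. This means a decomposition of cost at most $C_1\|W\|^2$ into defining relators of $\Gamma$, their inverses, and copies of square words.

We work at a large level $k$. Call a decomposition into such cells \emph{admissible} if it has cost at most $d_k^3$ and contains no square words of level greater than $k$. Its \emph{weight} $\nu\in\Z^{r_k}$ is the signed sum of the colors of its square words of level $k$. The word being decomposed then represents, in $\Gamma$, an element of $N_{<k}\oplus N_k$ whose second component is the class of $\nu$.

\begin{lem}\label{weight}
Fix $M$. For all sufficiently large $k$, the following hold.
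\begin{enumerate}
\item[(a)] If $W$ is null in $\Gamma/N$ and $\|W\|\le Md_k$, then every standard decomposition of $W$ is admissible, and its weight satisfies $|\nu|_1\le C_1(\|W\|/L_k)^2$.
\item[(b)] The weights of two admissible decompositions of the same word are congruent modulo $\phi_k(\langle\mathcal P_k\rangle)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{L}), a square word of level greater than $k$ costs more than $k^2d_k^2$. A square word of level $k$ costs at least $L_k^2$. This gives (a).

Two admissible decompositions of the same word combine to a decomposition of the empty word of cost at most $2d_k^3$. For large $k$ this is less than $2^{d_k-1}/C$. By Lemma \ref{G}, we can apply Theorem \ref{emb}(d) to $\widetilde G^{(k)}$ with $\tau=d_k-1$. This gives (b).
\end{proof}

The estimate in (a) is sharp up to a constant. If $0<|\nu|_1\le h_k^4$, some disc of level $k$ has side $\lceil\sqrt{|\nu|_1}\,\rceil$ and total color $\nu$. Let $Z(\nu)$ be its boundary word in the first copy of $X$, and let $Z(0)$ be empty. Then $Z(\nu)$ represents the class of $\nu$ in $N_k$, and
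\begin{equation}\label{Z}
\|Z(\nu)\|\le384L_k\sqrt{|\nu|_1}.
\end{equation}
This lets us lift divisions from $\Gamma/N$ to $\Gamma$ when the total weight vanishes.

\begin{lem}\label{lift}
For every $\e>0$ there is $\eta>0$, and for every $M$ there is then $K$, with the following property. Let $0<\delta<1$, let $k$ be sufficiently large in terms of $\e,M,\delta$, and let $\delta d_k\le n\le d_k/\delta$. Suppose that $W$ is null in $\Gamma$ and has an $(M,\eta n)$-division in $\Gamma/N$. Suppose that its cells $W_i$ have admissible decompositions of weights $\nu_i$, where
$$|\nu_i|_1\le\beta:=C_1(\eta n/L_k)^2\qquad\text{and}\qquad\sum\nu_i=0.$$
Then $W$ has a $(K,\e n)$-division in $\Gamma$.
\end{lem}

\begin{proof}
Call a word \emph{short} if it has length at most $\e n/4$ and represents an element of $N$. By (\ref{Z}), we can choose $\eta$ so that the $W_i$ and all words $Z(\nu)$ with $|\nu|_1\le\beta$ are short. The number $\beta$ is comparable to $h_k^2=k^2r_k^2$, so $M^2r_k\le\beta\le h_k^4$ for large $k$. By (\ref{L}), each element of $N_{<k}$ is represented by a word of length at most $L_k$, which is short for large $k$.

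Write $U\approx U'$ if $U(U')^{-1}$ has a $(K,\e n)$-division in $\Gamma$, with $K$ bounded in terms of $\e$ and $M$. We use this relation only boundedly many times. If $U,U',U''$ are short and $UU'=U''$ in $N$, then $UU'\approx U''$. A short word commutes, up to $\approx$, with any word of length $O(n)$, as we see by cutting the latter into pieces of length at most $\e n/4$. Hence
$$W\approx\prod W_i\approx\prod Z(\nu_i)\prod T_i,$$
where the $T_i$ are short words representing elements of $N_{<k}$. The product of these elements is trivial, because $W$ is null in $\Gamma$. All partial products are represented by short words, so $\prod T_i\approx1$.

The partial sums of the $\nu_i$ may be too large to be treated in the same way, so we first split each $\nu_i$ into $M$ nearly equal parts. Rounding coordinates toward zero, write $\nu_i=M\mu_i+\xi_i$ with $|\mu_i|_1\le\beta/M$ and $|\xi_i|_1\le Mr_k$. Put $\mu=\sum\mu_i$ and $\xi=\sum\xi_i$. Then $M\mu=-\xi$ and $|\xi|_1\le M^2r_k\le\beta$. We have
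$$\prod Z(\nu_i)\approx\prod Z(\mu_i)^MZ(\xi_i)\approx\Big(\prod Z(\mu_i)\Big)^M\prod Z(\xi_i)\approx Z(\mu)^MZ(\xi)\approx1,$$
since every partial sum that occurs has norm at most $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write
$$\mathcal A=\Z^\infty/\langle\rho_1,\rho_2,\dots\rangle,\qquad\Z^\infty=\bigcup_t\Z^t.$$
Inserting zero vectors if necessary, we may assume that $\rho_t\in\Z^t$. Choose $k_1<k_2<\cdots$ such that $r_{k_t}=t$ and $\mathcal P_{k_t}=\{\rho_1,\dots,\rho_t\}$. Let $d=(d_{k_t})$, and let $\omega$ be any non-principal ultrafilter. Below, $k$ stands for $k_t$ with $t$ large.

We first verify the hypothesis of Lemma \ref{pi}. Take $\eta$ from Lemma \ref{lift} for $\e=1/2$. Let $M$ be the bound on the number of cells which Lemma \ref{divide} gives for $C_1$ and $\eta$. Choose $\e_0\in(0,1)$ such that $C_1\e_0^2<1$ and $MC_1\eta^2\e_0^2<1$.

Let $W$ be a null word of $\Gamma$ of length $n\in[\delta d_k,\e_0d_k]$. By Lemma \ref{weight}(a), the cells of a standard decomposition of $W$ have length $O(L_k)=o(n)$. So Lemma \ref{divide} gives an $(M,\eta n)$-division of $W$ in $\Gamma/N$. Let $\nu_i$ be the weights of standard decompositions of its cells. Since $W$ is null in $\Gamma$, the sum $\sum\nu_i$ lies in the image of $\phi_k$. Its norm is at most $MC_1\eta^2\e_0^2h_k^2<h_k^2$, so it is zero. Lemma \ref{lift} now gives a $(K,n/2)$-division of $W$ in $\Gamma$, with $K$ independent of $\delta$. By Lemma \ref{pi},
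$$\pi_1(\Con(\Gamma,d))\cong\mathcal L/\mathcal L_{\e_0}.$$

Next we define a homomorphism $\theta\colon\mathcal L\to\mathcal A$. Given $(W_t)\in\mathcal L$, choose admissible decompositions of cost $O(d_k^2)$, for example standard ones. Their weights have norm $O(h_k^2)$ and are of the form $\phi_k(s_t)$. So the vectors $s_t$ lie in a set
$$\Big\{s\in\Z^\infty:\ \sum_ii|s_i|\le\text{const}\Big\}.$$
This set is finite, so $s_t$ is $\omega$-almost surely equal to a single vector $s$. Let $\theta((W_t))$ be the class of $s$ in $\mathcal A$. By Lemma \ref{weight}(b), this class does not depend on the chosen decompositions. Hence $\theta$ is a homomorphism. It is onto, since it sends $(Z(\phi_k(s)))$ to the class of $s$, and this sequence belongs to $\mathcal L$ by (\ref{Z}).

It remains to show that $\ker\theta=\mathcal L_{\e_0}$. A standard decomposition of a null word of $\Gamma$ of length at most $\e_0d_k$ has weight of norm less than $h_k^2$. This weight lies in the image of $\phi_k$, so it is zero. Hence $\mathcal L_{\e_0}\le\ker\theta$.

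Conversely, let $(W_t)\in\ker\theta$, with $\|W_t\|\le n=M_0d_k$. Take $\eta$ from Lemma \ref{lift} for $\e=\e_0/M_0$. As above, $W_t$ has an $(M_1,\eta n)$-division in $\Gamma/N$ for some constant $M_1$. The weights of standard decompositions of its cells add up, $\omega$-almost surely, to $\phi_k(s)$ for a fixed vector $s$. Since $\theta((W_t))=0$, we can write $s$ as a finite sum of vectors $\pm\rho_j$.

Let $B_{j,t}$ be the word read along the seam of the pillow of level $k$ corresponding to $\rho_j$. For fixed $j$ its length is $O(d_k)$. Cutting the back of the pillow into boundedly many small rectangles shows that $(B_{j,t})\in\mathcal L_{\e_0}$. Cutting the front instead gives a division of $B_{j,t}$ in $\Gamma/N$ into boundedly many cells of length at most $\eta n$. The decompositions of these cells into unit squares have weights of norm at most $(\eta n/L_k)^2$, and these weights add up to $\phi_k(\rho_j)$.

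Multiply $W_t$ by the words $B_{j,t}^{\mp1}$ corresponding to the summands of $s$. The product has a division which satisfies the hypothesis of Lemma \ref{lift}, so it defines an element of $\mathcal L_{\e_0}$. Hence $(W_t)\in\mathcal L_{\e_0}$. We conclude that $\pi_1(\Con(\Gamma,d))\cong\mathcal A$.
\end{proof}

\begin{rem}
Lemmas \ref{divide}, \ref{pi} and \ref{weight}(a) also show that $\Con(\Gamma/N,d)$ is simply connected for each of the scaling sequences $d$ used above. So at these scales the whole fundamental group of the cone of $\Gamma$ is due to the central subgroup $N$.
\end{rem}

\end{document}
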